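\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm-i}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Fl}{\mathbb F_\ell}
\newcommand{\V}{\mathcal V}
\newcommand{\Op}{\mathcal O}
\newcommand{\Hh}{\mathcal H}
\newcommand{\T}{\mathbf T}
\newcommand{\Ab}{\mathbf{Ab}}
\newcommand{\md}{\mathbf{mod}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Surj}{\mathrm{Surj}}
\newcommand{\colim}{\mathop{\mathrm{colim}}\limits}
\newcommand{\Lt}{\otimes^{\mathbf L}}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}

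\title{Stable homology of automorphism groups of free algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a non-abelian form of Scorichenko's theorem. For groups, for nilpotent groups, and for algebras over any operad without constants, the integral stable homology of the automorphism groups of the free objects, with coefficients in any polynomial bifunctor, is Hochschild homology of the category of free objects. Only untwisted group homology enters the answer. The result applies to the origin-preserving automorphism groups of polynomial rings and of free associative algebras, for which no generators are known. We deduce a vanishing theorem and a decomposition, governed by the Koszul dual operad, of their stable homology with tensor coefficients. For free rings we express the stable homology with adjoint coefficients in terms of $THH(\Z)$. We also show that the theorem is false for free Burnside groups.
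\end{abstract}

\subjclass[2020]{18A25, 18G15, 20J06, 14R10}

\maketitle

Functor homology reduces twisted stable homology to untwisted stable homology for two basic families of automorphism groups of free objects. For general linear groups this is Scorichenko's theorem \cite{Sco} (see \cite[\S 5.2]{D12}), which extends the identification of stable $K$-theory with topological Hochschild homology \cite{DM}. For automorphism groups of free groups, covariant coefficients were treated by Djament and Vespa \cite{DV} and contravariant coefficients by Djament \cite{D19}; the relevant Ext-groups were computed by Vespa \cite{V}. Topological methods give closely related results \cite{RW}, and Lindell \cite{L} used them to obtain the rational answer for mixed tensors. Our purpose is to show that one theorem underlies both families and holds for many other kinds of free objects, integrally and for all polynomial bifunctors.

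Let $\V$ be a variety of algebras, $F_n$ its free object of rank $n$, $\T$ the category with objects the $F_n$, and $G_n=\Aut(F_n)$. For a bifunctor $B:\T^{op}\times\T\to\Ab$ we put
$$H^{st}_*(B)=\colim_n H_*(G_n;B(F_n,F_n)).$$
For $A\in\T$ let $C(A)=\colim_n C_*(G_n;\Z[\Hom(F_n,A)])$. This complex is functorial in $A$, and its homology is a sum of untwisted homology groups of stabilizers. Let $E(A)$ be the colimit of the stabilizers of the projections $A*F_n\to A$. In particular $E(F_0)=G_\infty:=\colim_n G_n$. Here is our principal result.

\begin{thm-i}\label{A}
Let $\V$ be the variety of all groups, a variety of nilpotent groups, or the variety of algebras over an operad $\Op$ in abelian groups with $\Op(0)=0$. For every polynomial bifunctor $B$ there is a natural isomorphism
$$H^{st}_*(B)\simeq HH_*(\T;B\otimes C)$$
and a natural spectral sequence
$$E^2_{i,j}=HH_i\big(\T;H_j(E(-);B)\big)\Longrightarrow H^{st}_{i+j}(B).$$
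Here $H_j(E(-);B)$ is a bifunctor whose value on $(A',A)$ is the homology of the group $E(A)$ with trivial coefficients $B(A',A)$.
\end{thm-i}

An operad concentrated in arity one is a ring, and in that case Theorem \ref{A} is Scorichenko's theorem (Remark \ref{linear}). For groups it contains the vanishing theorem of \cite{DV}, and it has the shape of the bivariant formula proposed in \cite[\S 7]{D19}.

The proof uses no presentation of $G_n$, no highly connected complex and no homological stability. This matters for the operads of commutative and of associative algebras. There $G_n$ is the group of origin-preserving automorphisms of $k[x_1,\dots,x_n]$ or of $k\gen{x_1,\dots,x_n}$. In characteristic zero these groups contain wild automorphisms for $n=3$ \cite{SU,U}, and no generating sets are known for large $n$.

Let $k$ be a commutative ring and $\Op$ an operad in $k$-modules with $\Op(0)=0$ and $\Op(1)=k$. Let $V$ be the functor of indecomposables, so that $V(F_n)=k^n$, and let $V^{p,q}=V^{\otimes p}\otimes V^{*\otimes q}$, with tensor products over $k$.

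\begin{thm-i}\label{B}
\begin{enumerate}
\item If $p>q$ then $H^{st}_*(V^{p,q})=0$.
\item If $k=\Q$, $p\geq1$ and $\Op$ is a finitely generated binary Koszul operad, then
$$H^{st}_i(V^{p,q})\simeq\bigoplus_{m=p}^{q}H^{st}_{i-m+p}(V^{0,q-m})^{\oplus\binom qm e(m,p)},$$
where
$$e(m,p)=\sum_{f\in\Surj(m,p)}\ \prod_{a=1}^p\dim\Op^!(|f^{-1}(a)|).$$
In particular $H^{st}_*(V^{p,p})\simeq H_*(G_\infty;\Q)^{\oplus p!}$.
\item For the origin-preserving automorphism groups of $\Z\gen{x_1,\dots,x_n}$ we have
$$\colim_n H_i(G_n;M_n(\Z))\simeq H_i(G_\infty;\Z)\oplus\bigoplus_{j\geq2}H_{i-2j+1}(G_\infty;\Z/j).$$
\end{enumerate}
\end{thm-i}

The numbers $e(m,p)$ are the dimensions of the PROP generated by the Koszul dual operad $\Op^!$, which takes over the role played by the PROP of surjections in \cite{V}. For polynomial rings $e(m,p)$ is $p!$ times the number of permutations of $m$ letters with $p$ cycles. For free associative algebras it is $m!\binom{m-1}{p-1}$, and for free Lie algebras it is $|\Surj(m,p)|$. The analogous problem for Lie algebras of derivations in characteristic zero was solved by Dotsenko \cite{Do} using invariant theory. For free nilpotent groups, twisted homological stability is due to Szymik \cite{Sz}.

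Like Scorichenko's theorem, these results take untwisted homology as their input. We do not compute the homology of $G_\infty$ or of $E(A)$ for polynomial rings or free associative algebras, and the groups $H^{st}_*(V^{0,q})$ in Theorem \ref{B}(2) are left undetermined.

The statement of Theorem \ref{A} makes sense for every variety of groups, but it can fail, even for covariant coefficients.

\begin{thm-i}\label{C}
Let $\ell$ be a sufficiently large prime and let $\mathsf B(n,\ell)$ be the free Burnside group of rank $n$ and exponent $\ell$. Then
$$\colim_n H_2\big(\Aut(\mathsf B(n,\ell));\mathsf B(n,\ell)_{ab}\big)\neq0,$$
whereas the formula of Theorem \ref{A} would give zero.
\end{thm-i}

Theorem \ref{A} is proved one variable at a time. Section \ref{s1} treats the covariant variable, for all the groups $E(A)$. Its starting point is a contraction of a bar complex by means of a new generator, an idea taken from \cite{DV}. Section \ref{s2} treats the contravariant variable by a localization argument. The dimension shifting used there goes back to Scorichenko, and the use of an auxiliary target $A$ parallels \cite{D19,RW}. Section \ref{s3} computes the Tor-groups needed for tensor coefficients. The last section contains the proofs of Theorems \ref{B} and \ref{C}.

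\medskip

\textbf{Notation}: Throughout, $\V$ is a variety of $\Omega$-groups. This means that its finitary operations include a group law, written multiplicatively, and that $\{1\}$ is a subalgebra of every algebra. For algebras over an operad the group law is addition. The generators of $F_n$ are $x_1,\dots,x_n$, the coproduct is $*$, and $F_0$ is a zero object. If $F=F_n$, then $F*\gen t$ denotes $F_{n+1}$ with last generator $t$. The morphism $(f,w):F*\gen t\to F'$ extends $f:F\to F'$ and sends $t$ to $w$. For $w\in F$, the substitution $t\mapsto tw$ is an automorphism of $F*\gen t$ fixing $F$.

An element $g\in G_n$ acts on $B(F_n,F_n)$ by $B(g^{-1},g)$. Colimits over $n$ are formed using $g\mapsto g*\id$, the inclusion $F_n\to F_{n+1}$ and the retraction $(\id,1):F_{n+1}\to F_n$. We write $C_*$ for the bar complex of a group.

For $J\subset\{1,\dots,d+1\}$ let $e_J$ be the endomorphism of $F_{m+d+1}$ which sends $x_{m+i}$ to $1$ for $i\in\{1,\dots,d+1\}\setminus J$ and fixes the other generators. A functor $N$ on $\T$, of either variance, is \emph{polynomial of degree $\leq d$} if $\sum_J(-1)^{|J|}N(e_J)=0$ for all $m$. This holds when the $(d+1)$-st cross-effect of $N$ vanishes. A bifunctor is polynomial if, for some $d$, it has degree $\leq d$ in each variable.

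Let $P_m=\Z[\Hom(F_m,-)]$, so that $P_m\otimes P_n=P_{m+n}$, and let $\bar P=\ker(P_1\to\Z)$. The Hochschild homology $HH_*(\T;X)$ of a bifunctor $X$ is computed by the complex $\bigoplus_{A_0\to\dots\to A_s}X(A_s,A_0)$. For a complex of bifunctors, such as $(B\otimes C)(A',A)=B(A',A)\otimes C(A)$, we take the total complex. For $N$ contravariant put $(N\boxtimes P_m)(A',A)=N(A')\otimes P_m(A)$. The Yoneda lemma gives
\begin{equation}\label{yoneda}
HH_0(\T;N\boxtimes P_m)=N(F_m),\qquad HH_i(\T;N\boxtimes P_m)=0\quad(i>0).
\end{equation}

\section{Computation of the homology of $E(A)$ with covariant coefficients}\label{s1}

In this section $A=F_r$ is fixed. Let $\pi:F_{r+n}\to A$ be the retraction sending $x_i$ to $1$ for $i>r$. Let $\T_A$ be the category whose objects are the $F_{r+n}$, $n\geq0$, and whose morphisms are those commuting with $\pi$. For $F\in\T_A$ let $K(F)$ be the kernel of $\pi$, regarded as a group. Put $E_n=\Aut_{\T_A}(F_{r+n})$ and $K_n=K(F_{r+n})$. For a functor $X:\T_A\to\Ab$ put
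$$h_j(X)=\colim_n H_j(E_n;X(F_{r+n})).$$
The functors $h_j$ have long exact sequences and commute with filtered colimits. We call $X$ \emph{reduced} if $X(A)=0$.

The first proposition holds in every variety. For free groups, $A=F_0$ and constant coefficients, it is known with a stable range \cite{HVW}.

\begin{prop}\label{semi}
For every functor $X:\T_A\to\Ab$, the projections $K_n\rtimes E_n\to E_n$ induce an isomorphism
$$\colim_n H_*(K_n\rtimes E_n;X(F_{r+n}))\simeq h_*(X).$$
Consequently there is a spectral sequence, concentrated in the rows $j\geq1$,
\begin{equation}\label{ss}
E^2_{i,j}=h_i\big(H_j(K;X)\big)\Longrightarrow0,
\end{equation}
where $K(F)$ acts trivially on $X(F)$.
\end{prop}

\begin{proof}
The bar complex of $K$ gives a spectral sequence converging to the left-hand side, with $E^1_{s,j}=h_j(\Z[K^s]\otimes X)$ and with $d^1$ the bar differential $\partial=\sum(-1)^id_i$.

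Let $F=F_{r+n}$ and let $\iota:F\to F*\gen t$ be the inclusion. The map
$$[k_1,\dots,k_s]\otimes x\longmapsto[t,k_1,\dots,k_s]\otimes X(\iota)x$$
is equivariant along $E_n\to E_{n+1}$. The two ways of composing it with a stabilization differ by the exchange of the two new generators. This exchange lies in $E_{n+2}$ and centralizes $E_n$, so the two composites agree on homology. We obtain a map $\kappa:E^1_{s,j}\to E^1_{s+1,j}$.

Clearly $d_0\kappa=\id$ and $d_i\kappa=\kappa d_{i-1}$ for $i\geq2$. We claim that $d_1\kappa=\kappa d_0$ for $s\geq1$. By Shapiro's lemma it suffices to consider classes coming from $H_j(S;[k_1,\dots,k_s]\otimes X(F))$, where $S\subset E_n$ is the stabilizer of the tuple. On coefficients the two maps are
$$x\mapsto[tk_1,k_2,\dots,k_s]\otimes X(\iota)x\quad\text{and}\quad x\mapsto[t,k_2,\dots,k_s]\otimes X(\iota)x.$$
They differ by the automorphism $t\mapsto tk_1$. It lies in $E_{n+1}$, and it centralizes $S$ because $S$ fixes $k_1$. This proves the claim.

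Thus $\partial\kappa+\kappa\partial=\id$ for $s\geq1$. As $\partial:E^1_{1,j}\to E^1_{0,j}$ is zero, the first assertion follows. The bar complex of $K$ is the direct sum of its term of degree $0$ and its part in positive degrees. We have shown that the hyperhomology of the latter, tensored with $X$, vanishes. Its other hyperhomology spectral sequence is (\ref{ss}).
\end{proof}

To use (\ref{ss}) we need a class of functors containing both the polynomial functors and the functors $H_j(K;\Z)$. The latter need not be polynomial.

A map $\varphi$ from a group $\Gamma$ to an abelian group $\Lambda$ has \emph{degree $\leq d$} if its linear extension to $\Z[\Gamma]$ kills the $(d+1)$-st power of the augmentation ideal. Equivalently, for all $w_1,\dots,w_N\in\Gamma$, the function $\varepsilon\mapsto\varphi(w_1^{\varepsilon_1}\cdots w_N^{\varepsilon_N})$ on $\{0,1\}^N$ is a polynomial of degree $\leq d$ with coefficients in $\Lambda$. The second description shows that the tensor product of maps of degrees $\leq d$ and $\leq d'$ has degree $\leq d+d'$, and that their composite has degree $\leq dd'$.

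\begin{defi}
A functor $X:\T_A\to\Ab$ is \emph{locally polynomial} if, for every $F\in\T_A$ and every $x\in X(F*\gen t)$, there is an integer $d$ such that for all $f:F\to F'$ in $\T_A$ the map
$$K(F')\to X(F'),\qquad w\mapsto X(f,w)x$$
has degree $\leq d$. A functor is \emph{moderate} if it has a finite filtration with locally polynomial quotients. The variety $\V$ is \emph{admissible} if the functors $H_j(K;\Z)$ on $\T_A$ are moderate for all $A$ and $j$.
\end{defi}

\begin{prop}\label{adm}
The varieties of Theorem \ref{A} are admissible.
\end{prop}

We first record some closure properties.

\begin{lm}\label{closure}
\begin{enumerate}
\item A polynomial functor $M:\T\to\Ab$ is locally polynomial on $\T_A$.
\item Moderate functors are closed under subquotients, extensions, $\otimes$ and $\Tor^\Z_1$.
\item If $X$ is locally polynomial, so is the functor $F\mapsto H_j(X(F);\Z)$.
\end{enumerate}
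\end{lm}

\begin{proof}
(1) Let $M$ have degree $\leq d$. The value of $w\mapsto M(f,w)x$ on $(w_1-1)\cdots(w_{d+1}-1)$ is, up to sign, the image under $M(f,w_1,\dots,w_{d+1})$ of
$$\sum_J(-1)^{|J|}M(e_J)\,M(t\mapsto t_1\cdots t_{d+1})x=0.$$

(2) Locally polynomial functors are closed under subquotients, direct sums and tensor products. The group $\Tor_1^\Z(\Lambda,\Lambda')$ is naturally a quotient of $\bigoplus_{m\geq1}\Lambda[m]\otimes\Lambda'[m]$, where $[m]$ denotes $m$-torsion. So they are also closed under $\Tor_1^\Z$. The assertion for moderate functors follows, since $\otimes$ and $\Tor_1^\Z$ are half exact in each variable.

(3) A class in $H_j(X(F*\gen t))$ comes from some $z\in H_j(\Lambda)$, where $\Lambda$ is a finitely generated subgroup of $X(F*\gen t)$. The map $K(F')\to\Hom(\Lambda,X(F'))$ given by $w\mapsto X(f,w)|_\Lambda$ has degree bounded independently of $f$. It remains to see that $\alpha\mapsto\alpha_*z$ has degree $\leq j$ on $\Hom(\Lambda,X(F'))$. For $\alpha_1,\dots,\alpha_{j+1}$ in this group, the map $\sum_J(-1)^{|J|}(\sum_{i\in J}\alpha_i)_*$ factors through the summand $\widetilde H_j((B\Lambda)^{\wedge(j+1)})$ of $H_j(\Lambda^{j+1})$. This summand is zero.
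\end{proof}

\begin{proof}[Proof of Proposition \ref{adm}]
For algebras over an operad, $K(F)$ is an abelian group. An element of $K(F*\gen t)$ is a finite sum of multilinear operations applied to generators, so $K$ is locally polynomial. Now apply Lemma \ref{closure}(3).

In any variety of groups, $K(F*\gen t)$ is generated by $K(F)$ and the elements $ata^{-1}$ with $a\in A$. The image under $(f,w)$ of an element of $K(F)$ does not depend on $w$. The class of $f(a)wf(a)^{-1}$ in $H_1(K(F'))$ is additive in $w$. Hence $H_1(K)$ is locally polynomial. For the variety of all groups this suffices, because $K(F)$ is free.

In a nilpotent variety, the lower central quotient $\gamma_iK/\gamma_{i+1}K$ is a quotient of $H_1(K)^{\otimes i}$, so it is locally polynomial. Consider the Lyndon--Hochschild--Serre spectral sequence of the central extension $\gamma_iK/\gamma_{i+1}K\to K/\gamma_{i+1}K\to K/\gamma_iK$. By the universal coefficient theorem, Lemma \ref{closure} and induction on $i$, the functors $H_j(K/\gamma_{i+1}K)$ are moderate. Take $i$ to be the class of the variety.
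\end{proof}

We come to the main result of this section.

\begin{thm}\label{cov}
Let $\V$ be admissible. Then $h_*(X)=0$ for every reduced moderate functor $X$. In particular, for every polynomial functor $M:\T\to\Ab$, the maps $M(\pi)$ induce an isomorphism
$$h_*(M)\simeq H_*(E(A);M(A)),$$
where $E(A)$ acts trivially on $M(A)$.
\end{thm}

The link with the bottom row of (\ref{ss}) is provided by the next lemma.

\begin{lm}\label{socle}
Let $X\neq0$ be a reduced moderate functor. There are a locally polynomial functor $Y$ and a non-zero natural map $H_1(K)\otimes Y\to X$.
\end{lm}

\begin{proof}
Passing to a subfunctor, we may suppose that $X$ is locally polynomial. Let $Y(F)$ consist of the $y\in X(F*\gen t)$ such that, for all $f:F\to F'$, the map $w\mapsto X(f,w)y$ is a homomorphism $K(F')\to X(F')$. This is a subfunctor of the locally polynomial functor $X(-*\gen t)$. The formula $w\otimes y\mapsto X(\id,w)y$ defines a natural map $H_1(K)\otimes Y\to X$. Every $y\in Y(F)\subset X(F*\gen t)$ lies in its image: push $y$ forward to $Y(F*\gen t)$ and take $w=t$. So it suffices to show that $Y\neq0$.

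Choose an object of least rank on which $X$ is non-zero. Since $X$ is reduced, it has the form $F*\gen t$ with $X(F)=0$. Take $x\neq0$ in $X(F*\gen t)$ and put $\varphi_f(w)=X(f,w)x$. Let $d$ be the least integer such that all the $\varphi_f$ have degree $\leq d$. Writing $\iota$ for inclusions of $F$, we have $\varphi_\iota(t)=x$ and $\varphi_\iota(1)=0$, so $d\geq1$. Put
$$y=\varphi_\iota\big((t_1-1)\cdots(t_d-1)\big)\in X(F*\gen{t_1,\dots,t_d}).$$
Then $X(f,w_1,\dots,w_d)y=\varphi_f((w_1-1)\cdots(w_d-1))$. By minimality of $d$ one of these elements is non-zero, so $y\neq0$. They are additive in $w_d$, because $ww'-1=(w-1)+(w'-1)+(w-1)(w'-1)$. Hence $y\in Y(F*\gen{t_1,\dots,t_{d-1}})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cov}]
Let $i\geq0$ and suppose that $h_{i'}$ vanishes on reduced moderate functors for all $i'<i$.

Let $Y$ be locally polynomial. For $j\geq1$ the functor $H_j(K;Y)$ is reduced. It is moderate by admissibility, the universal coefficient theorem and Lemma \ref{closure}. In the spectral sequence (\ref{ss}) for $Y$, no differential enters the position $(i,1)$. The differentials leaving it land in subquotients of the groups $h_{i-j}(H_j(K;Y))$, $j\geq2$, which are zero. Therefore $h_i(H_1(K)\otimes Y)=0$. Every subfunctor of $H_1(K)\otimes Y$ is reduced and moderate, so it is killed by $h_{i-1}$. It follows that $h_i$ vanishes on every quotient of $H_1(K)\otimes Y$.

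Now let $X$ be reduced and moderate. As $h_i$ commutes with filtered colimits, Zorn's lemma gives a maximal subfunctor $X'\subset X$ with $h_i(X')=0$. If $X'\neq X$, then Lemma \ref{socle} and the previous paragraph give a non-zero subfunctor of $X/X'$ killed by $h_i$. Its preimage in $X$ contradicts maximality. Thus $h_i(X)=0$, which completes the induction.

For the last assertion, apply this to the kernel of the surjection $M(\pi):M(F)\to M(A)$, using Lemma \ref{closure}(1).
\end{proof}

\section{Computation of $H^{st}_*(B)$}\label{s2}

Theorem \ref{cov} concerns only the projections $A*F_n\to A$, whereas the complex $C(A)$ involves all morphisms $F_n\to A$. We shall see that the projections are singled out by a localization, and that this localization does not change Hochschild homology with polynomial coefficients.

Let $A=F_r$. Consider the category of pairs $(F_n,f)$ with $f:F_n\to A$, the morphisms being those over $A$. For a functor $X$ from this category to $\Ab$, put
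$$\Hh_j(X)=\bigoplus_{n\geq0}H_j\Big(G_n;\bigoplus_{f:F_n\to A}X(F_n,f)\Big),$$
graded by $n$. For $a\in A$, the inclusions $(F,f)\to(F*\gen t,(f,a))$ induce an endomorphism $s_a$ of $\Hh_j(X)$ of degree one. These endomorphisms commute, since the exchange of two new generators centralizes $G_n$.

Let $S_j(X)$ be the part of degree zero of $\Hh_j(X)[s_1^{-1}]$, where $1$ is the neutral element of $A$. In other words, $S_j(X)$ is the colimit over $n$ of the summands of $\Hh_j(X)$. It carries commuting operators $u_a=s_as_1^{-1}$, with $u_1=\id$. We write $[u^{-1}]$ for localization at all the $u_a$.

\begin{lm}\label{loc1}
There is an isomorphism $S_j(X)[u^{-1}]\simeq h_j(X|_{\T_A})$, natural in $X$.
\end{lm}

\begin{proof}
Call a pair \emph{split} if it lies in the $G_{r+n}$-orbit of $(F_{r+n},\pi)$ for some $n$. A split pair remains split when a generator is added: in the standard pair, a new generator $t$ with image $a$ can be replaced by $ta^{-1}$. Any pair $(F_n,f)$ becomes split after adding generators $y_1,\dots,y_r$ which map to the generators of $A$. Indeed, we can then replace each generator $x_i$ of $F_n$ by $x_iv_i^{-1}$, where $v_i$ is $f(x_i)$ written in the $y$'s.

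So the split pairs span a submodule of $\Hh_j(X)$ which contains $s_{x_1}\cdots s_{x_r}\Hh_j(X)$. This submodule and $\Hh_j(X)$ have the same localization at all the $s_a$. By Shapiro's lemma the submodule is $\bigoplus_nH_j(E_n;X(F_{r+n},\pi))$, and $s_1$ acts on it by stabilization. It remains to show that $s_a=s_1$ on it once $s_1$ is inverted.

Define $\rho:K_n\rtimes E_n\to E_{n+1}$ by letting $\rho(k,g)$ extend $g$ and send $t$ to $tk$. Define a section $\sigma_a:E_n\to K_n\rtimes E_n$ by $\sigma_a(g)=(a\,g(a)^{-1},g)$. Both are homomorphisms. The automorphism $g*\id$ sends the generator $t'=ta^{-1}$ to $t'a\,g(a)^{-1}$. Hence $s_a=\rho_*\sigma_{a*}$.

The sections $\sigma_a$ commute with stabilization. By Proposition \ref{semi}, they all induce the same map in the colimit. So for $z\in H_j(E_n;X(F_{r+n},\pi))$ we have $\sigma_{a*}s_1^Nz=\sigma_{1*}s_1^Nz$ for large $N$. Applying $\rho_*$ gives $s_as_1^Nz=s_1^{N+1}z$.
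\end{proof}

A \emph{bifunctor with operators} is a bifunctor $X$ together with commuting endomorphisms $u_a$ of $X(A',A)$, for $a\in A$. We require that they be natural in $A'$, that $u_1=\id$, and that $X(A',f)u_a=u_{f(a)}X(A',f)$ for every morphism $f$ with source $A$. Such objects form an abelian category, and $X[u^{-1}]$ is again one of them.

\begin{lm}\label{loc2}
Let $X$ be a bifunctor with operators which has degree $\leq d$ in the contravariant variable. Then $HH_*(\T;X)\to HH_*(\T;X[u^{-1}])$ is an isomorphism.
\end{lm}

\begin{proof}
We first prove a form of Pirashvili's vanishing lemma \cite{P}: for every bifunctor $Y$ of contravariant degree $\leq d$,
\begin{equation}\label{pira}
HH_*(\T;Y\otimes\bar P^{\otimes(d+1)})=0.
\end{equation}
The bifunctor $Y$ is a quotient of $\bigoplus_mY(-,F_m)\boxtimes P_m$. Iterating, we resolve $Y$ by sums of bifunctors $N\boxtimes P_m$ with $N$ of degree $\leq d$. Since $\bar P$ takes free values, we may assume that $Y=N\boxtimes P_m$. Now $P_m\otimes\bar P^{\otimes(d+1)}$ is the summand of $P_{m+d+1}$ cut out by the idempotent $\sum_J(-1)^{d+1-|J|}e_J$. This idempotent acts as zero on $N(F_{m+d+1})$, so (\ref{pira}) follows from (\ref{yoneda}).

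Call a bifunctor with operators \emph{negligible} if it has contravariant degree $\leq d$ and each of its elements is killed by a monomial in the $u_a$. The kernel and the cokernel of $X\to X[u^{-1}]$ are negligible. So it suffices to prove that $HH_*(\T;Y)=0$ for $Y$ negligible. Consider the natural map
$$\mu:Y\otimes\bar P^{\otimes(d+1)}\to Y,\qquad y\otimes\bigotimes_i([a_i]-[1])\mapsto\prod_i(u_{a_i}-\id)\,y.$$
If a monomial $v$ kills $y$, then $y=(\id-v)y$, and $\id-v$ lies in the ideal generated by the $u_a-\id$. Hence $\mu$ is onto. Let the operators act on the source of $\mu$ through the factor $Y$. Then $\mu$ commutes with them, so $\ker\mu$ is negligible. By (\ref{pira}) we have $HH_i(\T;Y)\simeq HH_{i-1}(\T;\ker\mu)$, and we conclude by induction on $i$.
\end{proof}

Together with Proposition \ref{adm}, the following result gives Theorem \ref{A}.

\begin{thm}\label{main}
The isomorphism and the spectral sequence of Theorem \ref{A} exist for every admissible variety and every polynomial bifunctor $B$.
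\end{thm}

\begin{proof}
Define a complex of bifunctors by
$$D(A',A)=\colim_nC_*\big(G_n;\Z[\Hom(F_n,A)]\otimes B(A',F_n)\big).$$
By (\ref{yoneda}), the Hochschild homology of $B(-,F_n)\boxtimes P_n$ is $B(F_n,F_n)$, in degree zero. The identification is $[f]\otimes b\mapsto B(f,F_n)b$, which is $G_n$-equivariant and compatible with stabilization. Therefore
$$HH_*(\T;D)\simeq H^{st}_*(B).$$

The formula $[f]\otimes b\mapsto[f]\otimes B(A',f)b$ defines a morphism $\theta:D\to B\otimes C$. Fix $A'$ and $A$, and consider the two functors on pairs
$$X(F_n,f)=B(A',F_n),\qquad X'(F_n,f)=B(A',A),$$
the second of which is constant. The value of $H_j(\theta)$ on $(A',A)$ is the map $S_j(X)\to S_j(X')$ induced by the maps $B(A',f)$. Thus $H_j(\theta)$ is a morphism of bifunctors with operators, and both are polynomial in $A'$. By Lemma \ref{loc1}, its localization is the map
$$h_j(B(A',-))\longrightarrow H_j(E(A);B(A',A)),$$
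which is an isomorphism by Theorem \ref{cov}. By Lemma \ref{loc2}, $H_j(\theta)$ therefore induces an isomorphism on Hochschild homology. Comparing hyperhomology spectral sequences, we find that $\theta$ does too. This proves the isomorphism of the theorem.

The hyperhomology spectral sequence of $B\otimes C$ has $E^2_{i,j}=HH_i(\T;H_j(B\otimes C))$. By Lemma \ref{loc2} we may replace the coefficients by
$$H_j(E(-);B):=H_j(B\otimes C)[u^{-1}].$$
This bifunctor has the stated values by Lemma \ref{loc1}.
\end{proof}

\begin{rem}
The proof only requires each functor $B(A',-)$ to be moderate on every $\T_A$. For example, tensor powers of the free algebra itself are allowed in the covariant variable when $\V$ is given by an operad.
\end{rem}

\begin{rem}\label{linear}
For modules over a ring $R$ we have $E_n=(R^n)^r\rtimes GL_n(R)$. The functors $F\mapsto H_j(F^r)$, $j\geq1$, are reduced and locally polynomial on $\T_{F_0}$. Theorem \ref{cov} thus gives $H_*(E(A))\simeq H_*(GL_\infty(R))$. By Lemmas \ref{loc1} and \ref{loc2} we may then replace $C$ by the constant complex $C_*(GL_\infty(R);\Z)$. This is Scorichenko's theorem.
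\end{rem}

\section{Tensor products and the Koszul dual operad}\label{s3}

In this section functors take values in modules over a commutative ring $k$, and tensor products are over $k$. Let $V$ be a functor from $\T$ to finitely generated free $k$-modules which takes coproducts to direct sums. Put
$$\mathbf t(m)=V^{*\otimes m}\Lt_\T V,\qquad\mathbf c(m)=V^{*\otimes m}\Lt_\T(k\otimes_\Z C).$$
Since $F_0$ is terminal, $k\Lt_\T X\simeq X(F_0)$ for every $X$. Hence $\mathbf t(0)\simeq0$ and $\mathbf c(0)\simeq C_*(G_\infty;k)$.

\begin{prop}\label{split}
If $\V$ is admissible, $H^{st}_*(V^{p,q})$ is the homology of
$$\bigoplus_{f:\{1,\dots,q\}\to\{0,\dots,p\}}\mathbf c(|f^{-1}(0)|)\Lt\mathbf t(|f^{-1}(1)|)\Lt\cdots\Lt\mathbf t(|f^{-1}(p)|).$$
In particular $H^{st}_*(V^{0,q})\simeq H_*(\mathbf c(q))$.
\end{prop}

This rests on the sum-diagonal argument used in \cite[\S 2]{V}, which is valid in any variety.

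\begin{lm}\label{diag}
Let $X_0,\dots,X_p$ be non-negatively graded complexes of functors on $\T$ with flat values. Then
$$V^{*\otimes q}\Lt_\T(X_0\otimes\cdots\otimes X_p)\simeq\bigoplus_{f:\{1,\dots,q\}\to\{0,\dots,p\}}\ \bigotimes_{a=0}^p\big(V^{*\otimes|f^{-1}(a)|}\Lt_\T X_a\big),$$
where the tensor product on the right is derived.
\end{lm}

\begin{proof}
Resolve each $X_a$ by sums of functors $k\otimes_\Z P_m$. By flatness and the identity $P_m\otimes P_n=P_{m+n}$, the tensor product of these resolutions is a projective resolution of $X_0\otimes\cdots\otimes X_p$. The result follows from the Yoneda lemma and the natural decomposition
$$V^*(A_0*\cdots*A_p)^{\otimes q}\simeq\bigoplus_f\bigotimes_aV^*(A_a)^{\otimes|f^{-1}(a)|}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{split}]
The Hochschild complex of $V^{p,q}\otimes_\Z C$ is the two-sided bar construction which computes $V^{*\otimes q}\Lt_\T(V^{\otimes p}\otimes_\Z C)$. Apply Theorem \ref{main} and Lemma \ref{diag}.
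\end{proof}

Now let $\V$ be the variety of algebras over an operad $\Op$ in $k$-modules with $\Op(0)=0$ and $\Op(1)=k$. Let $V$ be the functor of indecomposables.

\begin{prop}\label{tor}
\begin{enumerate}
\item If $k=\Q$, then $H_*(\mathbf t(m))$ is the homology of the bar construction of $\Op$ in arity $m$. If $\Op$ is a finitely generated binary Koszul operad and $m\geq1$, it is concentrated in degree $m-1$, where it has dimension $\dim\Op^!(m)$.
\item If $k=\Z$ and $\Op$ is the associative operad, then $H_*(\mathbf t(1))\simeq THH_*(\Z)$.
\end{enumerate}
\end{prop}

We reduce both statements to the category $\md$ of finitely generated free $k$-modules. Suppose that the underlying module $U(A)$ of a free algebra $A$ is free, as it is in both cases. Functors on $\md$ are extended to all free modules by filtered colimits.

\begin{lm}\label{change}
For every functor $\Phi$ on $\md$ there is an isomorphism
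$$\Tor^\T_*(V^{*\otimes m},\Phi\circ U)\simeq\Tor_*^{\md}(\Id^{*\otimes m},\Phi),$$
induced by the functor $V:\T\to\md$ and the projection $U\to V$.
\end{lm}

\begin{proof}
The functor $\Phi\mapsto\Phi\circ U$ is exact and preserves sums. It sends $k[\Hom(k^n,-)]$ to the projective functor $k[\Hom(F_n,-)]$. For these generators both sides are $((k^n)^*)^{\otimes m}$, in degree zero, and the map is the identity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tor}]
For $k=\Z$ or $\Q$, the theorem of Pirashvili and Waldhausen \cite{PW} states that $\Tor_*^{\md}(\Id^*,\Id)\simeq THH_*(k)$. For $k=\Q$ this is $\Q$, in degree zero.

(1) We first recall the classical case of vector spaces. By Lemma \ref{diag}, $\Tor_*^{\md}(\Id^*,\Id^{\otimes m})=0$ for $m\geq2$. Linear duality gives $\Tor_*^{\md}(\Id^{*\otimes m},\Id)=0$ for $m\geq2$. By Lemma \ref{diag} again, $\Tor_*^{\md}(\Id^{*\otimes m},\Id^{\otimes n})$, for $n\geq1$, is the regular representation of $\mathfrak S_m$ in degree zero if $m=n$, and vanishes otherwise. So for a Schur functor $\Phi=\bigoplus_{n\geq1}\Phi(n)\otimes_{\mathfrak S_n}\Id^{\otimes n}$, Lemma \ref{change} gives
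$$V^{*\otimes m}\Lt_\T(\Phi\circ U)\simeq\Phi(m).$$

Consider the simplicial bar construction $s\mapsto\Op^{\circ s}(U(A))$. Its first face is induced by the augmentation $\Op\to\Id$, its inner faces by composition in $\Op$, and its last face by the algebra structure of $A$. For $A$ free it has an extra degeneracy, so it is a resolution of the functor $V$. Hence $\mathbf t(m)$ is computed by the simplicial vector space $s\mapsto\Op^{\circ s}(m)$.

The composite $\Op(U(A))\to U(A)\to V(A)$ equals the composite $\Op(U(A))\to\Op(V(A))\to V(A)$, whose second map is the augmentation. By the description of the isomorphism in Lemma \ref{change}, the last face of $\Op^{\circ\bullet}(m)$ is therefore induced by the augmentation. So $\Op^{\circ\bullet}(m)$ is the simplicial bar construction of $\Op$ in arity $m$. It has the same homology as the operadic bar construction \cite[\S 4]{F}. For a binary Koszul operad this homology is the Koszul dual cooperad, which lies in degree $m-1$.

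(2) The complex $\cdots\to U^{\otimes3}\to U^{\otimes2}\to U$, with the bar differential, is a resolution of $V$. Indeed $\Tor_s^{\Z\gen{x_1,\dots,x_n}}(\Z,\Z)$ is $V(F_n)$ for $s=1$ and vanishes for $s\geq2$. Since $U(F_0)=0$, Lemma \ref{diag} gives $V^*\Lt_\T U^{\otimes s}\simeq0$ for $s\geq2$. Hence $\mathbf t(1)\simeq V^*\Lt_\T U$, and Lemma \ref{change} finishes the proof.
\end{proof}

\section{Applications}

We begin with automorphism groups of free algebras over an operad.

\begin{proof}[Proof of Theorem \ref{B}]
An operad in $k$-modules is an operad in abelian groups with the same algebras. So the variety is admissible, and Proposition \ref{split} applies. Since $\mathbf t(0)\simeq0$, a map $f$ contributes only if its image contains $\{1,\dots,p\}$. There is no such map if $p>q$, which proves (1).

In general, such a map consists of a subset of $\{1,\dots,q\}$ with $m$ elements and a surjection from this subset onto $\{1,\dots,p\}$. Under the hypotheses of (2), Proposition \ref{tor}(1) shows that the tensor product of the corresponding complexes $\mathbf t(|f^{-1}(a)|)$, $a\geq1$, has its homology in degree $m-p$. Its dimension is $\prod_a\dim\Op^!(|f^{-1}(a)|)$. This proves (2).

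For $p=q=1$ the complex of Proposition \ref{split} is $C_*(G_\infty;k)\Lt\mathbf t(1)$. By B\"okstedt's computation \cite{B} (see also \cite{FP}), $THH_*(\Z)$ is $\Z$ in degree $0$, is $\Z/j$ in degree $2j-1$, and vanishes in positive even degrees. A complex of abelian groups is quasi-isomorphic to its homology, so Proposition \ref{tor}(2) gives (3).
\end{proof}

\begin{rem}
For free groups and $V$ the abelianization, \cite[Theorem 1]{V} shows by duality that $\mathbf t(m)$ is $\Z$ in degree $m-1$. By \cite[Theorem 4]{V}, which uses \cite{D19}, the rational homology of $\mathbf c(m)$ lies in degree $m$ and its dimension is the number of partitions of a set with $m$ elements. Proposition \ref{split} then shows that $H^{st}_*(V^{p,q})\otimes\Q$ lies in degree $q-p$. Its dimension is the number of partitions of $\{1,\dots,q\}$ with $p$ of the parts labelled $1,\dots,p$. This agrees with \cite[Theorem A]{L}.
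\end{rem}

We turn to Theorem \ref{C}, where Proposition \ref{semi} is used to produce homology classes. Let $\V$ be the variety of groups of exponent $\ell$, for a sufficiently large prime $\ell$. For $n\geq2$ write $F_n=\mathsf B(n,\ell)=\Gamma/R$, with $\Gamma$ absolutely free of rank $n$. We use the following results of Ol'shanskii \cite[\S\S 18--19 and Theorem 31.1]{O}. There is a subset of $\Gamma$, whose elements are called periods, such that:
\begin{itemize}
\item every element of $F_n$ is conjugate to a power of the image of a period;
\item $R/[R,\Gamma]$ is a free abelian group with basis the $\ell$-th powers of the periods.
\end{itemize}

A class $c\in H^2(F_n;\Fl)$ determines a central extension of $F_n$ by $\Fl$. For $w\in F_n$ let $\psi_c(w)\in\Fl$ be the $\ell$-th power of a lift of $w$. It does not depend on the lift.

\begin{lm}\label{power}
For $n\geq2$, the map $c\mapsto\psi_c$ is a bijection from $H^2(F_n;\Fl)$ onto the set of class functions $\psi:F_n\to\Fl$ satisfying $\psi(w^j)=j\psi(w)$ for all $w$ and $j$. It commutes with pullback along homomorphisms.
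\end{lm}

\begin{proof}
The map is additive and natural, and it takes values in the stated set. If $\psi_c=0$, the extension has exponent $\ell$, so it splits because $F_n$ is free in $\V$. Conversely, let $\psi$ be given. Define a homomorphism $R/[R,\Gamma]\to\Fl$ by sending the $\ell$-th power of a period to the value of $\psi$ on the image of that period. Pushing out the central extension $\Gamma/[R,\Gamma]$ gives a class $c$. The functions $\psi_c$ and $\psi$ agree on the images of the periods, hence everywhere.
\end{proof}

Regard $F_n$ as a subgroup of $F_{n+1}$, so that $G_\infty$ acts on $F_\infty=\bigcup F_n$.

\begin{lm}\label{chiral}
There is an element $w_0\neq1$ of $F_2$ such that $w_0,w_0^2,\dots,w_0^{\ell-1}$ lie in distinct $G_\infty$-orbits.
\end{lm}

\begin{proof}
By the Lazard correspondence \cite{La}, $F_N/\gamma_\ell F_N$ is the group associated with the free nilpotent Lie algebra of class $\ell-1$ on $\Fl^N$. Its top component is the Lie power $L_{\ell-1}(\Fl^N)$, on which $G_N$ acts through $GL_N(\Fl)$.

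Let $W=\Fl^2$, with basis $x,y$. The component of degree $\ell-1$ of the free metabelian Lie algebra on $W$ is $S^{\ell-3}(W)\otimes\Lambda^2W$. Choose $v\in L_{\ell-1}(W)$ whose image in this quotient is
$$x\,y^2(x+y)^{\ell-6}\otimes(x\wedge y),$$
and let $w_0\in F_2$ be a lift of $v$. It suffices to show that $gv=jv$, with $g\in GL_N(\Fl)$ and $j\in\Fl^\times$, forces $j=1$.

The smallest subspace $W'\subset\Fl^N$ with $v\in W'^{\otimes(\ell-1)}$ is $W$. Indeed it is not a line, since $v$ is non-zero and maps to zero in the symmetric power. So $g$ preserves $W$. It then preserves the polynomial $xy^2(x+y)^{\ell-6}$ up to a scalar. The three exponents are distinct, so $g$ preserves each of the lines spanned by $x$, $y$ and $x+y$. Hence $g$ acts on $W$ by a scalar $\lambda$, and $j=\lambda^{\ell-1}=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Define $\psi:F_\infty\to\Fl$ by $\psi(w)=j$ if $w$ lies in the orbit of $w_0^j$ with $1\leq j\leq\ell-1$, and by $\psi(w)=0$ otherwise. By Lemma \ref{chiral} this function is well defined. It is $G_\infty$-invariant and satisfies $\psi(w^j)=j\psi(w)$. By Lemma \ref{power} it defines $G_n$-invariant classes $c_n\in H^2(F_n;\Fl)$, compatible with restriction, with $c_2\neq0$. These classes give a non-zero linear form on $\colim_nH_0(G_n;H_2(F_n;\Fl))$.

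Now consider the spectral sequence (\ref{ss}) for $A=F_0$ and $X=\Fl$, so that $K(F)=F$ and $E_n=G_n$. We have just shown that $E^2_{0,2}\neq0$. The abutment is zero, and the only differential involving this position comes from $E^2_{2,1}$. Hence
$$\colim_nH_2(G_n;(F_n)_{ab})=E^2_{2,1}\neq0.$$
On the other hand, the bifunctor $B(A',A)=A_{ab}$ is constant in the contravariant variable. So $HH_*(\T;B\otimes C)$ is the homology of $(F_0)_{ab}\otimes C(F_0)$, which is zero.
\end{proof}

\end{document}
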